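\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{exa}[thm]{Example}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\def\C{\mathbb C} \def\Z{\mathbb Z} \def\Q{\mathbb Q}
\def\P{\mathbb P} \def\Gm{\mathbb G_m}
\def\Kb{\overline{K}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\disc}{disc}

\begin{document}
\title[Finite birational automorphisms of threefolds]{Orders of finite birational automorphisms of rationally connected threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a complex rationally connected threefold is rational if and only if it has finite groups of birational automorphisms of arbitrarily large order. This answers a question of Prokhorov and Shramov. Examples show that no single bound works for all non-rational threefolds. However, once the order of a finite birational automorphism exceeds an absolute constant, a non-rational rationally connected threefold carries a fibration preserved by its whole birational automorphism group. A uniform bound for non-rational $\Q$-Fano threefolds follows.
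\end{abstract}

\maketitle

\section{Introduction}

A group has {\em bounded finite subgroups} if the orders of its finite subgroups are bounded. We consider this property for the group $\Bir(X)$ of birational automorphisms of a rationally connected threefold $X$. It fails when $X$ is rational, since $\Bir(X)$ then contains a torus. A non-rational $X$ admits no torus action on any birational model. But each finite subgroup becomes regular on a model of its own, and these models need not form a bounded family. Prokhorov and Shramov \cite{PS18} asked whether $X$ must be rational when $\Bir(X)$ has unbounded finite subgroups.

The earlier results in this direction concern groups of large rank. By \cite{PS16}, a finite subgroup of $\Bir(X)$ has an abelian subgroup of bounded index with at most three generators. Xu \cite{Xu} showed that a rationally connected $n$-fold with a faithful action of $(\Z/p)^n$ is rational when the prime $p$ is large in terms of $n$; see Golota \cite{Go} for the groups $(\Z/N)^n$. Loginov \cite{Lo} has recently classified the finite abelian groups which act on some rationally connected threefold. For conics and surfaces over fields containing all roots of unity, the corresponding boundedness problems were treated by Bandman--Zarhin \cite{BZ} and Shramov--Vologodsky \cite{SV}.

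The essential case of the question is that of cyclic groups. Here a single action, however large, does not force rationality, as the next two examples show. Both are conic bundles over a rational surface, so they are rationally connected.

\begin{exa}\label{ex1}
For $m\geq 3$, let $X$ be the threefold
\[x^2=(1+s^{2m}+t^{2m})\,y^2+(1+2s^{2m}+3t^{2m}).\]
The group $(\Z/2m)^2$ acts by scaling $s$ and $t$. The discriminant in $\P^2$ is the union of two smooth curves of degree $2m$ meeting transversally. Its degree is at least $12$, so $X$ is not rational by Sarkisov's theorem \cite{Sa}.
\end{exa}

\begin{exa}\label{ex2}
Let $X$ be the threefold
\[x^2-ty^2=s(s-1)(s+1)(s-t^m).\]
If $\zeta$ is a primitive $2m$-th root of unity, then $(x,y,s,t)\mapsto(x,\zeta^{-1}y,s,\zeta^2t)$ has order $2m$. Over $\C(t)$ the equation defines a conic bundle surface with four degenerate fibres. The splitting field of its Picard group is $\C(\sqrt t)$ for every $m$, but two of the four fibres collide whenever $t^m=\pm1$. Proposition \ref{heavy} will show that $X$ is not rational for large $m$.
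\end{exa}

In these examples the threefold changes with $m$. Our main result says that this cannot be avoided.

\begin{thm}\label{main}
A rationally connected threefold $X$ is rational if and only if $\Bir(X)$ has finite subgroups of arbitrarily large order.
\end{thm}

The two examples also represent the only two ways in which large orders arise. A subfield $K=\C(t)$ of $\C(X)$ is a {\em pencil} if $\C(X)$ is the function field of a geometrically rational surface over $K$. A subfield $k\supset\C$ is a {\em conic fibration} if $\C(X)$ is the function field of a smooth conic over $k$.

\begin{thm}\label{uniform}
There is an absolute constant $c$ with the following property. Let $X$ be a non-rational rationally connected threefold with a birational automorphism of finite order greater than $c$. Then $X$ has a pencil or a conic fibration which is preserved by $\Bir(X)$ and is contained in $\C(S)$ for every Mori fibre space $X'\to S$ that is a model of $X$.
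\end{thm}

\begin{cor}\label{fano}
The orders of the finite subgroups of $\Bir(X)$ are bounded by an absolute constant as $X$ ranges over the non-rational Fano threefolds of Picard number one with $\Q$-factorial terminal singularities.
\end{cor}

\begin{rem}
That a sufficiently twisted fibration is birationally unique is a principle due to Sarkisov \cite{Sa} for conic bundles and to Pukhlikov \cite{Pu} for del Pezzo fibrations. We need it with no control on the singularities of the models, and for generic fibres which are not themselves birationally rigid. We therefore measure the twisting by a birational invariant of the generic fibre. The use of the boundedness of Fano varieties to restrict Sarkisov links follows \cite{BLZ,BY}. Because of this step, we obtain no explicit value of $c$.
\end{rem}

Section \ref{pencils} attaches to a pencil a finite subset of $\P^1$ and establishes its properties. Section \ref{rigidity} shows that the pencil is unique when this set is large. The two theorems and the corollary are deduced in Section \ref{characterization}.\\

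\noindent{\bf Notation and Conventions:}
The ground field is $\C$, and $X$ always denotes a rationally connected threefold. A {\em model} is a variety together with an identification of its function field with a given field. A {\em Mori fibre space} is projective, with $\Q$-factorial terminal total space.

A {\em Mori surface} over a field is a smooth projective geometrically rational surface which is either del Pezzo of Picard number one, or has Picard number two and a chosen conic bundle structure. A {\em Mori model} of a pencil $K$ is a Mori surface over $K$ with function field $\C(X)$.

For a conic fibration $k$, we write $\alpha\in\mathrm{Br}(k)[2]$ for the class of the conic. If $S$ is a normal model of $k$, then $\Delta_S$ is the reduced sum of the prime divisors of $S$ along which $\alpha$ has a non-trivial residue. Each residue is a double cover of the corresponding curve. By {\em reciprocity} we mean the following fact \cite{AM}: through any smooth point of $S$ there pass an even number of branches of $\Delta_S$ whose double cover is ramified at that point.

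\section{On pencils and conic fibrations}\label{pencils}

A smooth projective geometrically rational surface over $K=\C(t)$ has a $K$-point \cite{GHS}. The classification of links between surfaces therefore gives the following.

\begin{thm}\label{isk}(\cite[Theorems 2.5, 2.6 and \S4]{Is})
A Mori surface $V$ over $K$ is $K$-rational if and only if $K_V^2\geq5$. If $K_V^2\leq4$, then every Mori surface birational to $V$ is obtained, up to isomorphism, by a sequence of the following moves.
\begin{itemize}
\item[(a)] An elementary transformation of a conic bundle.
\item[(b)] The blow-up of a $K$-point on a quartic del Pezzo surface, which gives a cubic surface with a conic bundle, or its inverse.
\item[(c)] The exchange of the two conic bundles on a del Pezzo surface of Picard number two and degree $1$, $2$ or $4$.
\end{itemize}
\end{thm}

The Bertini and Geiser links are absent from this list because they do not change the isomorphism class. We call a pencil {\em admissible} if $1\leq K_V^2\leq4$ for one, and hence for every, Mori model $V$.

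Suppose that a pencil $K$ lies in a conic fibration $k$. Then $k=K(s)$ by Tsen's theorem, and a relatively minimal conic bundle $V\to\P^1_K$ with the given generic fibre is a Mori model of $K$. Its degenerate fibres lie over the points where $\alpha$ ramifies. Their number over $\Kb$ is $a=8-K_V^2$, so admissibility means $4\leq a\leq7$.

\begin{lem}\label{torus}
In each of the following cases $X$ is rational.
\begin{enumerate}
\item $\Gm$ acts non-trivially on a model of $X$.
\item For some conic fibration $k$, the group $\Gm$ acts non-trivially on a smooth quasi-projective model $S$ of $k$ and preserves $\Delta_S$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that the action is faithful. A dense invariant open subset is then a product $\Gm\times Y$. In (1), $Y$ is a rationally connected surface, hence rational. In (2), $Y$ is a rational curve, and we can take the open subset disjoint from $\Delta_S$. The pencil $\C(Y)\subset k$ has $a\leq2$, so Theorem \ref{isk} applies.
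\end{proof}

Let $V$ be a Mori surface over $K=\C(t)$ with $K_V^2\leq4$. Let $L(V)$ be the splitting field of the Galois module $\Pic(V_{\Kb})$. We define a finite set $\Lambda(V)$ as the set of all cross-ratios of ordered quadruples of
\begin{itemize}
\item degenerate fibres, if $V$ is a conic bundle;
\item singular members of the pencil of quadrics through $V\subset\P^4$, if $V$ is a quartic del Pezzo surface of Picard number one;
\item degenerate fibres of any one conic bundle on $V_{\Kb}$, if $V$ is a del Pezzo surface of Picard number one and degree at most $3$.
\end{itemize}
In the last case all the conic bundles on $V_{\Kb}$ are used. Each of these fibres and quadrics is determined by divisor classes, so $\Lambda(V)\subset L(V)$. The set $\Lambda(V)$ is stable under $\lambda\mapsto1-\lambda$.

\begin{lem}\label{invariance}
The field $L(V)$ and the set $\Lambda(V)$ depend only on the birational class of $V$ over $K$.
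\end{lem}
\begin{proof}
We go through Theorem \ref{isk}. For a conic bundle, $L(V)$ is the field of definition of the components of the degenerate fibres. It is determined by the residues of $\alpha$, so move (a) changes nothing. Moves (b) and (c) clearly preserve $L(V)$.

In (b), let $x$ be the centre, and let $Q_\mu$, $\mu\in\P^1$, be the quadrics through the quartic surface. The conic bundle is cut out by the tangent hyperplanes $T_xQ_\mu$, which depend linearly on $\mu$. If $Q_\mu$ is singular, then $T_xQ_\mu\cap Q_\mu$ is a pair of planes and the fibre is degenerate. This accounts for all five degenerate fibres.

In (c) with degree $1$ or $2$, the Bertini or Geiser involution exchanges the two conic bundles. In degree $4$ the two conic bundles present $V$ as a double cover of $\P^1\times\P^1$, branched along a smooth curve $C$ of bidegree $(2,2)$. The two quadruples are the branch loci of two double covers $C\to\P^1$. Since $C$ has genus one, they have the same cross-ratios.
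\end{proof}

For an admissible pencil $K$ we may now write $L$ and $\Lambda$. Its {\em singular set} $\Sigma(K)\subset\P^1$ consists of the points above which $L/K$ is ramified or some element of $\Lambda$ has a zero or a pole. This set is finite. By Lemma \ref{invariance}, it is preserved by every element of $\Bir(X)$ which preserves $K$.

\begin{lem}\label{three}
If $X$ has an admissible pencil $K$ with $|\Sigma(K)|\leq2$, then $X$ is rational.
\end{lem}
\begin{proof}
We may assume $\Sigma(K)\subset\{0,\infty\}$. Then $L=\C(\tau)$ with $\tau^e=t$. For $\lambda\in\Lambda$, both $\lambda$ and $1-\lambda$ are units of $\C[\tau,\tau^{-1}]$, so $\lambda$ is constant. Let $V$ be a Mori model.

Suppose first that $V$ has Picard number one. We claim that $V_{\Kb}\simeq D_{\Kb}$ for a complex del Pezzo surface $D$. In degree $4$ this follows by diagonalizing the pencil of quadrics. In degree at most $3$, write $V_{\Kb}$ as the blow-up of points $p_1,p_2,\dots$ of $\P^2$, where $p_1,\dots,p_4$ is the standard frame. The lines through $p_1$ give a conic bundle whose degenerate fibres are the lines $p_1p_j$, and likewise for $p_2$. The coordinates of each further point are determined by cross-ratios in these two conic bundles, so they are constant.

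Thus $V$ is the twist of $D$ by a homomorphism $\Gal(\Kb/K)\to\Aut(D)$. As $\Aut(D)$ acts faithfully on $\Pic(D)$, the homomorphism factors through $\Gal(L/K)=\mu_e$. Hence $X$ is birational to $(D\times\Gm)/\mu_e$, and Lemma \ref{torus} (1) applies.

Suppose next that $V$ is a conic bundle, and let $k$ be the function field of its base. The base with its $a\geq4$ marked points is a twist of a constant pair $(\P^1,Z)$. The group $\Aut(\P^1,Z)$ acts faithfully on $Z$, so the twist is again split by $L$. Therefore
\[S=(\P^1\times\Gm)/\mu_e\longrightarrow\Gm/\mu_e\]
is a smooth model of $k$, and the horizontal part of $\Delta_S$ is $(Z\times\Gm)/\mu_e$. The double covers of its components are dominated by $L$, so they are unramified on $S$. By reciprocity, the residue along any fibre is an unramified cover of $\P^1$, and so is trivial. Thus $\Delta_S=(Z\times\Gm)/\mu_e$, and Lemma \ref{torus} (2) applies.
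\end{proof}

The next lemma is an explicit form of the canonical bundle formula.

\begin{lem}\label{height}
Let $K=\C(t)$ be an admissible pencil contained in a conic fibration $k$. Let $S$ be a normal projective model of $k$, and let $F\subset S$ be the closure of a general fibre of $t$. Then
\[K_S+\frac12\Delta_S-\Bigl(\frac{|\Sigma(K)|}{42}-2\Bigr)F\]
is $\Q$-linearly equivalent to an effective $\Q$-divisor.
\end{lem}
\begin{proof}
The assertion is preserved by birational pushforward. So we may assume that $S$ is smooth and that $t$ is a morphism $f\colon S\to\P^1$. Write $k=K(s)$, with $\alpha$ unramified at $s=\infty$. Let $s_1,\dots,s_a\in L$ be the ramification points, and put $P=\prod(s-s_i)\in K[s]$ and $n=a(a-1)\leq42$. Consider the relative forms
\[\omega_{ij}=d\log\frac{s-s_i}{s-s_j},\qquad
\Theta=\prod_{i\neq j}\omega_{ij}=\pm\frac{\disc(P)}{P^{2(a-1)}}\,(ds)^{\otimes n}.\]
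Each $\omega_{ij}$ is determined by its poles and residues, so $\Theta$ does not depend on the coordinate $s$. It is a rational section of $\omega_{S/\P^1}^{\otimes n}$. The horizontal part of its divisor is $-2(a-1)\Delta^h$, where $\Delta^h$ is the horizontal part of $\Delta_S$.

Let $E$ be a component of multiplicity $m$ in the fibre over a point $b$, which we may take to be finite. Let $\nu_E$ be the order of $\Theta$ along $E$, and let $\epsilon_E\in\{0,1\}$ be the coefficient of $E$ in $\Delta_S$. On the normalization of $S$ in $Lk$, each $2$-form $\omega_{ij}\wedge d\log(t-b)$ has at most a simple pole along every prime divisor. Having at most logarithmic poles can be tested after a finite cover, so
\begin{equation}\label{log}
\nu_E\geq n(m-1)\geq0.
\end{equation}
We claim that
\begin{equation}\label{gain}
\nu_E+\frac n2\,\epsilon_E\geq m\qquad\text{if }b\in\Sigma(K).
\end{equation}
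For $m\geq2$ this follows from \eqref{log}. If $m=1$, we can contract all the other components of the fibre. So we can choose $s$ such that $E$ is the fibre over $b$ of the product $\P^1_s\times\P^1_t$ and $\Delta^h$ misses the point $s=\infty$ of $E$. Then $P$ is monic with coefficients regular at $b$, and $\nu_E$ is the order of $\disc(P)$ at $b$.

If \eqref{gain} fails, then $\nu_E=\epsilon_E=0$. The first equality shows that $\Delta^h$ is \'etale over $b$ in the product, and that the elements of $\Lambda$ are units above $b$. The second, with reciprocity, shows that the double covers of the components of $\Delta^h$ are unramified above $b$. Hence $L/K$ is unramified at $b$ and $b\notin\Sigma(K)$. This proves the claim.

Since $K_{S/\P^1}\sim K_S+2F$, we obtain
\[n\Bigl(K_S+2F+\frac12\Delta_S\Bigr)\sim\frac{(a-1)(a-4)}2\,\Delta^h+\sum_E\Bigl(\nu_E+\frac n2\,\epsilon_E\Bigr)E\ \geq\sum_{b\in\Sigma(K)}f^*b.\]
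Dividing by $n\leq 42$ gives the lemma.
\end{proof}

We shall also run the minimal model program with boundary $\frac14\Delta_S$. The following is a variant of the program of Chan and Ingalls \cite{CI} for orders.

\begin{lem}\label{mmp}
Let $k$ be a conic fibration and $S$ a smooth projective model of $k$.
\begin{enumerate}
\item An irreducible curve $C$ with $C^2<0$ and $(K_S+\frac14\Delta_S)\cdot C<0$ is a $(-1)$-curve.
\item Suppose that $\Delta_S$ has normal crossings, and let $p\colon W\to S$ be a birational morphism from a smooth projective surface. Then $K_W+\frac14\Delta_W-p^*(K_S+\frac14\Delta_S)$ is effective, and its support is the exceptional locus of $p$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) This is clear if $C\not\subset\Delta_S$. Otherwise $(K_S+C)\cdot C<0$, so $C$ is a smooth rational curve. Its double cover has at least two branch points, so $(\Delta_S-C)\cdot C\geq2$ by reciprocity. Hence $0>-2-C^2+\frac14(C^2+2)$, that is, $C^2>-2$.

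(2) The pair $(S,\frac14\Delta_S)$ is terminal, and $\Delta_W$ is the sum of the strict transform of $\Delta_S$ and some exceptional curves.
\end{proof}

We call a conic fibration {\em large} if $K_S+\frac14\Delta_S$ is pseudo-effective on some smooth projective model on which $\Delta_S$ has normal crossings. By Lemma \ref{mmp} (2) and pushforward, it is then pseudo-effective on every $\Q$-factorial projective model.

\section{Rigidity}\label{rigidity}

We rely on the following results.

\begin{thm}\label{recall}
\begin{enumerate}
\item (\cite{Co}, \cite[\S3 and \S4]{BLZ}) A birational map between three-dimensional Mori fibre spaces is a composite of isomorphisms and Sarkisov links. For a link from $X_1\to S_1$ to $X_2\to S_2$ there are contractions $S_i\to B$ compatible with the link, and a $\Q$-factorial terminal threefold $T$ over $B$ with $\rho(T/B)=2$ and $-K_T$ nef and big over $B$. For each $i$, either $S_i=B$, or $\rho(S_i/B)=1$ and $X_i$ is isomorphic to $T$ in codimension one over $B$.
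\item (\cite{B1,B2}) Terminal projective threefolds $T$ with $-K_T$ nef and big form a bounded family. In particular $(-K_T)^3$ is bounded, and $|-rK_T|$ defines a birational map for some $r$ independent of $T$.
\item (\cite[Theorem 1.2.7]{MP}, \cite[\S3]{P18}) Let $\pi\colon X_1\to S_1$ be a three-dimensional Mori fibre space over a surface. Then $S_1$ has Du Val singularities, the discriminant curve of $\pi$ is $\Delta_{S_1}$, and $\pi_*(K_{X_1}^2)\equiv-4K_{S_1}-\Delta_{S_1}$.
\end{enumerate}
\end{thm}

The next two lemmas control the links with $\dim B<\dim S_1$.

\begin{lem}\label{curve}
Consider a link between models of $X$ with $\dim S_1=2$ and $\dim B\leq1$. Let $N$ be a general fibre of $S_1\to B$ if $B$ is a curve, and let $N=-K_{S_1}$ if $B$ is a point. Then $N$ is a nef Cartier divisor, ample in the second case, and
\[\Bigl(K_{S_1}+\frac14\Delta_{S_1}\Bigr)\cdot N<0,\qquad\Bigl(K_{S_1}+\frac12\Delta_{S_1}\Bigr)\cdot N<9.\]
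\end{lem}
\begin{proof}
The threefolds $X_1$ and $T$ are isomorphic in codimension one over $B$. If $B$ is a curve, the general fibre of $X_1\to B$ is thus a weak del Pezzo surface. It is a conic bundle over $N\simeq\P^1$, so its degree is $8-\Delta_{S_1}\cdot N>0$. As $K_{S_1}\cdot N=-2$, the first inequality follows.

If $B$ is a point, then $S_1$ is a rational Du Val surface of Picard number one. So $N$ is ample and Cartier, with $N^2\leq9$. The divisor $D=-K_{X_1}$ is big, and some multiple of it has no fixed components. Write $D\sim_\Q A+E$ with $A$ ample and $E$ effective. Then
\[(-4K_{S_1}-\Delta_{S_1})\cdot N=D^2\cdot\pi^*N\geq D\cdot A\cdot\pi^*N\geq A^2\cdot\pi^*N>0.\]
In both cases $-K_{S_1}\cdot N\leq9$, so the second inequality follows from the first.
\end{proof}

\begin{lem}\label{bounded}
There is an absolute constant $M_0$ with the following property. If $S_1\simeq\P^1$ and $B$ is a point in a link, and if the pencil $K=\C(S_1)$ is admissible, then $|\Sigma(K)|\leq M_0$.
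\end{lem}
\begin{proof}
Again $X_1$ and $T$ are isomorphic in codimension one. By Theorem \ref{recall} (2), the system $|-rK_{X_1}|$ maps $X_1$ birationally onto a threefold of bounded degree in some $\P^l$, and $l$ is then bounded too. A general fibre $Y$ of $X_1\to\P^1$ is a del Pezzo surface, mapped by a subsystem of $|-rK_Y|$. Its image has degree at most $4r^2$. Hence the image $\Gamma$ of $X_1$ in $\P^l\times\P^1$ has bounded bidegree, and lies in one of finitely many Chow varieties.

Suppose that $|\Sigma|$ tends to infinity along a sequence $\Gamma_i$. Let $Z$ be a minimal closed subset of a Chow variety containing $\Gamma_i$ for infinitely many $i$. Then $Z$ is irreducible, and each of its dense open subsets contains $\Gamma_i$ for infinitely many $i$. Let $\Omega$ be an algebraic closure of $\C(Z)$. The generic fibre of $\Gamma_\Omega\to\P^1_\Omega$ is a geometrically rational surface over $\Omega(t)$, because this holds for a dense set of specializations. Choose a Mori surface $V$ birational to it, and let $C\to\P^1_\Omega$ be the Galois cover which splits its Picard group.

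These data spread out over a variety $Z'$ generically finite over $Z$. After shrinking $Z'$, the curves $C_z$ are irreducible, and their Galois groups act on the geometric Picard groups as at the generic point. So $V_z$ is a Mori model of the pencil on $\Gamma_z$, and $L(V_z)=\C(C_z)$. In particular $K_V^2\leq4$. After a further shrinking, $\Lambda(V_z)$ is the specialization of $\Lambda(V)$, and the numbers of branch points, zeros and poles do not depend on $z$. Thus $|\Sigma|$ is bounded on a dense open subset of $Z$, a contradiction.
\end{proof}

Put $M=\max(M_0,462)$. We call a pencil $K$ {\em heavy} if it is admissible and $|\Sigma(K)|>M$. The coefficient $|\Sigma(K)|/42-2$ in Lemma \ref{height} then exceeds $9$.

\begin{prop}\label{heavy}
A heavy pencil of $X$ is contained in $\C(S)$ for every Mori fibre space $X'\to S$ that is a model of $X$. Moreover, $X$ has at most one heavy pencil.
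\end{prop}
\begin{proof}
Let $K$ be heavy. The minimal model program over $\P^1$ gives one Mori fibre space with $K\subset\C(S)$. By Theorem \ref{recall} (1), it is enough to show that $K\subset\C(S_1)$ implies $K\subset\C(B)$ in any link, since $\C(B)\subset\C(S_2)$.

This is clear if $\dim B=\dim S_1$. If $S_1$ is a curve, then $\C(S_1)=K$, and $B$ cannot be a point by Lemma \ref{bounded}. Suppose finally that $\dim S_1=2$, $\dim B\leq1$ and $K\not\subset\C(B)$. Take $F$ as in Lemma \ref{height} and $N$ as in Lemma \ref{curve}. Then $F\cdot N$ is a positive integer, so Lemma \ref{height} gives $(K_{S_1}+\frac12\Delta_{S_1})\cdot N>9$. This contradicts Lemma \ref{curve}.

Now let $K\neq K'$ be heavy pencils, and fix one Mori fibre space. The function field $k$ of its base contains both, and each of them is algebraically closed in $\C(X)$. So $k$ is a conic fibration. Choose a smooth projective model $S$ of $k$ on which both pencils are morphisms, with general fibres $F$ and $F'$. Then $F\cdot F'\geq1$, and Lemma \ref{height} gives $(K_S+\frac12\Delta_S)\cdot F'>9$. But this number is at most $-2+\frac72$, because $K'$ is admissible.
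\end{proof}

In particular a threefold with a heavy pencil is not rational. The pencil $\C(t)$ in Example \ref{ex2} has $a=4$ and $|\Sigma|\geq2m$, which justifies the claim made there.

The first assertion of the next proposition is Sarkisov's theorem \cite{Sa}, with pseudo-effectivity in place of effectivity.

\begin{prop}\label{large}
Suppose that $X$ has a large conic fibration $k$. Then $k=\C(S)$ for every Mori fibre space $X'\to S$ that is a model of $X$. Moreover, the elements of finite order in $\Bir(X)$ have bounded order.
\end{prop}
\begin{proof}
The minimal model program over a model of $k$ gives one Mori fibre space with $\C(S)=k$. In a link with $\C(S_1)=k$, the first inequality of Lemma \ref{curve} excludes $\dim B\leq1$. So $k=\C(B)\subset\C(S_2)$, and equality holds since $k$ is algebraically closed in $\C(X)$. This proves the first assertion. It follows that $X$ is not rational, and that $\Bir(X)$ preserves $k$ and $\alpha$.

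Take a smooth projective model of $k$ on which $\Delta$ has normal crossings, and run the $(K+\frac14\Delta)$-minimal model program. By Lemma \ref{mmp} (1) it ends with a smooth surface $S_0$ on which $D_0=K_{S_0}+\frac14\Delta_{S_0}$ is nef. An element of $\Bir(X)$ induces a birational self-map of $S_0$. Let $p,q\colon W\to S_0$ be a sufficiently high resolution of this map. Since $\alpha$ is preserved, Lemma \ref{mmp} (2) gives
\[K_W+\tfrac14\Delta_W=p^*D_0+E_p=q^*D_0+E_q,\]
where $E_p$ and $E_q$ are effective, with supports the exceptional loci of $p$ and $q$. Both expressions are Zariski decompositions, so $E_p=E_q$ and the map is biregular. We obtain a homomorphism $\Bir(X)\to\Aut(S_0,\Delta_{S_0})$.

An element of finite order $m>2$ in the kernel would act on the conic over $k$ with two geometric fixed points. These are distinguished by their multipliers $\zeta\neq\zeta^{-1}$ in $\C$, so each is defined over $k$ (cf.\ \cite{BZ}). This would make $X$ rational. So the kernel has no such element.

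It remains to bound the finite subgroups of $\Aut(S_0,\Delta_{S_0})$. Their images in $GL(\Pic(S_0))$ are bounded by Minkowski's theorem. The subgroup acting trivially on $\Pic(S_0)$ is a linear algebraic group, and it contains no torus by Lemma \ref{torus} (2). Its identity component is therefore unipotent, and its finite subgroups embed in its finite group of components.
\end{proof}

\section{Characterization of rationality}\label{characterization}

We first fix two constants. Terminal Fano threefolds form a bounded family. So do the pairs $(S,\Delta)$ consisting of a smooth del Pezzo surface and a reduced divisor with $-(K_S+\frac14\Delta)$ ample. Their automorphism groups are the stabilizers of points in finitely many Hilbert schemes, for a pluri-anticanonical embedding. Hence these linear algebraic groups have at most $c_0$ components, for an absolute constant $c_0$. If one of them has an element of finite order greater than $c_0$, then its identity component has a non-trivial semisimple element, and so contains $\Gm$. Let $c_1$ be the order of the Weyl group $W(E_8)$.

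\begin{prop}\label{dichotomy}
Let $X$ be non-rational, and let $g\in\Bir(X)$ have finite order $m>2c_0$. Then $X$ has either a large conic fibration, or an admissible pencil $K$ with $|\Sigma(K)|\geq m/c_1$.
\end{prop}
\begin{proof}
Assume that $X$ has no large conic fibration, and put $G=\langle g\rangle$. It suffices to find a $G$-invariant admissible pencil $K$ such that the kernel of $G\to\Aut(\P^1)$ has order at most $c_1$. Indeed, the image of $G$ acts freely outside two points of $\P^1$ and preserves $\Sigma(K)$. By Lemma \ref{three}, the set $\Sigma(K)$ then contains a free orbit of this image.

We regularize the action and run the $G$-equivariant minimal model program \cite{P21}. This gives a terminal model $X'$ and a $G$-equivariant contraction $X'\to Z$, with $\dim Z\leq2$ and $-K_{X'}$ relatively ample.\\

\noindent{\bf Step 1: $\dim Z=0$.} Here $X'$ is a terminal Fano threefold. As $m>c_0$, it carries a non-trivial action of $\Gm$. This contradicts Lemma \ref{torus} (1).\\

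\noindent{\bf Step 2: $\dim Z=1$.} The field $K=\C(Z)$ is an invariant pencil, and the generic fibre is a del Pezzo surface. Since $X$ is not rational, Theorem \ref{isk} shows that this surface has degree at most $4$ and that $K$ is admissible. The automorphism group of such a surface embeds in $W(E_8)$. So the kernel of the action on $Z$ has order at most $c_1$.\\

\noindent{\bf Step 3: $\dim Z=2$.} The field $k=\C(Z)$ is an invariant conic fibration, and $G$ preserves $\alpha$. As in the proof of Proposition \ref{large}, the kernel of the action on $k$ has order at most $2$. Choose a smooth projective $G$-model of $k$ on which $\Delta$ has normal crossings, and run the $G$-equivariant $(K+\frac14\Delta)$-minimal model program. By Lemma \ref{mmp} (1), each step contracts disjoint $(-1)$-curves. Since $k$ is not large, we reach a smooth surface $S$ with an equivariant extremal contraction to a point or to $\P^1$.

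In the first case $\Pic(S)^G$ has rank one and $-(K_S+\frac14\Delta_S)$ is ample, so $S$ is a del Pezzo surface. The order of $g$ on $S$ is at least $m/2>c_0$. Hence $\Aut(S,\Delta_S)$ contains $\Gm$, contrary to Lemma \ref{torus} (2).

In the second case we obtain an invariant pencil $K\subset k$. A general fibre $F$ satisfies $(K_S+\frac14\Delta_S)\cdot F<0$, so $a=\Delta_S\cdot F\leq7$. Also $a\geq4$, because $X$ is not rational. Thus $K$ is admissible. A finite cyclic group acting faithfully on $\P^1_{\Kb}$ and preserving these $a$ points has order at most $7$. So the kernel of $G\to\Aut(\P^1)$ has order at most $14$, which is less than $c_1$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{uniform}.}
Put $c=\max(2c_0,c_1M)$. By Proposition \ref{dichotomy}, $X$ has a large conic fibration or a heavy pencil. By Propositions \ref{large} and \ref{heavy}, this subfield is the only one of its kind, so it is preserved by $\Bir(X)$. The same propositions show that it lies in $\C(S)$ for every Mori fibre space $X'\to S$ that is a model of $X$.\qed\\

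\noindent{\bf Proof of Theorem \ref{main} and Corollary \ref{fano}.}
If $X$ is rational, then $\Bir(X)$ contains $\Gm$. Let $X$ be non-rational. We first bound the finite orders $m$ of elements of $\Bir(X)$. If $X$ has a large conic fibration, this is Proposition \ref{large}. Otherwise Proposition \ref{dichotomy} gives $m\leq c$ or $m\leq c_1|\Sigma(K)|$ with $K$ a heavy pencil. By Proposition \ref{heavy} this pencil depends only on $X$, so $m$ is again bounded. If $X$ is a Fano threefold as in Corollary \ref{fano}, then it is a Mori fibre space over a point, and $m\leq c$ by Theorem \ref{uniform}.

Finally, let $G\subset\Bir(X)$ be finite, acting on a smooth projective model. By \cite[Theorem 4.2]{PS16}, a subgroup of absolutely bounded index has a fixed point. This subgroup acts faithfully on the tangent space there. By Jordan's theorem for $GL_3(\C)$, the group $G$ therefore has an abelian subgroup with at most three generators and of index at most an absolute constant $J$. If every element of $G$ has order at most $m_0$, then $|G|\leq Jm_0^3$. Both statements follow.\qed

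\end{document}
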